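\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\Ai}{\mathrm{Ai}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Astat}{\mathcal{A}_{\rm stat}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defin}[prop]{Definition}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\newenvironment{remark}{\begin{rem}\normalfont}{\end{rem}}

\title{Brownian Motions with One-Sided Collisions:\\ Bounded Distance from the Stationary\\ KPZ Fixed Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

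\begin{document}
\maketitle
\sloppy

\begin{abstract}
We study infinitely many Brownian motions on the line, each reflected off its left neighbor, with Poisson initial positions. Ferrari, Spohn and Weiss showed that at one large time $t$ the fluctuations of order $t^{1/3}$ are described by the Airy$_{\rm stat}$ process. We prove that the whole particle system can be coupled with a single stationary KPZ fixed point so that, without any rescaling, their difference is a stationary random field up to an additive constant. The error is thus of order one in probability, uniformly over all times and all labels. We bound its tail by a power, and we show that no coupling makes it bounded in $L^1$. The proof is a multi-scale construction based on time reversal.
\end{abstract}

\section{Introduction}\label{SectIntro}
Let $x_n(t)$, $n\in\Z$, be the positions of Brownian particles on the real line, ordered as $x_n(t)\leq x_{n+1}(t)$. Particle $n+1$ is reflected when it meets particle $n$, while particle $n$ does not notice the collision. The Poisson point process of intensity one is invariant under this dynamics, and we take it as initial condition. Perturbations then travel along the characteristic $n=t$. Ferrari, Spohn and Weiss \cite[Theorem~2.2]{FSW15} proved that near this line
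\begin{equation}\label{eqFSW}
\lim_{t\to\infty}t^{-1/3}\big(x_{\lfloor t+2rt^{2/3}\rfloor}(t)-2t-2rt^{2/3}\big)=\Astat(r),
\end{equation}
jointly in law for finitely many values of $r$. The limit process had been found before for the TASEP \cite{BFP10}, and its one-point law in \cite{BR00}.

Since then \eqref{eqFSW} has been extended to several times and to general initial data. Nica, Quastel and Remenik \cite{NQR20} proved convergence to the KPZ fixed point of \cite{MQR21}, and Dauvergne, Ortmann and Vir\'ag \cite{DOV22} showed that the underlying last passage times converge to the directed landscape. In terms of the stationary KPZ fixed point $\fh$, these results provide for each large $T$ a coupling in which
\begin{equation}\label{eqKnown}
x_n(t)=n+t+\fh\big(t,\tfrac{n-t}{2}\big)+o(T^{1/3})
\end{equation}
for $t$ of order $T$ and $n-t$ of order $T^{2/3}$. An explicit coupling of Brownian last passage percolation with the directed landscape was later built from the RSK correspondence by Dauvergne and Vir\'ag \cite{DV24}. For one-point distributions of several solvable models, the finite time corrections are known to be of order one in the original units \cite{FF11}. One may ask whether the entire random field can be approximated to this precision.

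We show that it can. Theorem~\ref{thmMain} gives one coupling, not depending on any scale $T$, in which the error in \eqref{eqKnown} is tight uniformly over all $t$ and $n$. In particular, \eqref{eqFSW} holds with an error of order $t^{-1/3}$, for all times on the same probability space and with no restriction on $r$. We are not aware of an earlier coupling with this property for a model in the KPZ class.

Couplings of short time steps cannot simply be concatenated, because their errors add up along geodesics. We therefore work from large scales down to small ones, as Koml\'os, Major and Tusn\'ady did for random walks \cite{KMT75}, but we use maximal couplings in place of quantile couplings. At each scale we match rounded data of space-time boxes exactly. A match at scale $T$ fails with probability at most $T^{-c}$, which is summable over the scales. Hence any polynomial rate of convergence suffices as input, however poor. The main task is to show that the rounded data of a box screen its content from the rest of space-time. This rests on time reversal: the future and the past depend on the present configuration only near certain maximizers, and the two sets of maximizers avoid each other.

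\section{Main results}\label{SectResults}
Let $B_n$, $n\in\Z$, be independent two-sided standard Brownian motions. We refer to their increments as the noise. For $s\leq t$ and $k\leq n$ set
\begin{equation}
L(s,k;t,n)=\sup_{s=s_k\leq\dots\leq s_{n+1}=t}\ \sum_{i=k}^n\big(B_i(s_{i+1})-B_i(s_i)\big),
\end{equation}
and let $L=-\infty$ for $k>n$. The reflected Brownian motions evolve by
\begin{equation}\label{eqDyn}
x_n(t)=\max_{k\leq n}\{x_k(s)+L(s,k;t,n)\}.
\end{equation}
Independent exponential gaps of mean one are invariant \cite[Section~3]{FSW15}. We use this stationary system, extended to all $t\in\R$ and normalized by $x_0(0)=0$. The law of its increments is invariant under translations of $\R\times\Z$.

Let $\cL(s,u;s',v)$, $s<s'$, be the directed landscape, with the time coordinates written first, and let $\cS(u,v)=\cL(0,u;1,v)$ be the Airy sheet. We use the following facts \cite{DOV22,DV21}. The field $\cS(u,v)+(u-v)^2$ is stationary in both variables, and it is an Airy$_2$ process in each of them. On the unit square it has modulus of continuity $\Xi\sqrt{d\log(2/d)}$ at distance $d$, where $\E\,e^{c\,\Xi^{3/2}}<\infty$. The field $\cS(-u,-v)$ has the same law as $\cS$.

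\begin{defin}[Stationary KPZ fixed point, see \cite{MQR21,BSS22}]\label{DefFP}
This is the random continuous function $\fh$ on $\R^2$ with $\fh(0,0)=0$ and the following properties. For every $s$, the process $\fh(s,\cdot)-\fh(s,0)$ is a two-sided Brownian motion of variance $2$, independent of $\cL$ after time $s$, and
\begin{equation}
\fh(s',v)=\max_{u\in\R}\{\fh(s,u)+\cL(s,u;s',v)\},\qquad s'>s.
\end{equation}
\end{defin}

Our main result is the following.

\begin{thm}\label{thmMain}
The particle system, a stationary KPZ fixed point $\fh$ and a real random field $e$ can be defined on one probability space so that
\begin{equation}\label{eqMain}
x_n(t)=n+t+\fh\big(t,\tfrac{n-t}{2}\big)+e(t,n)-e(0,0)\qquad\text{for all }t\in\R,\ n\in\Z.
\end{equation}
The field $e$ is stationary under translations of $\R\times\Z$, jointly with the increments of $x$ and $\fh$. There are constants $c,C>0$ such that
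\begin{equation}\label{eqTail}
\Pb\big(|e(t,n)|>y\big)\leq Cy^{-c}\qquad\text{for all }y>0.
\end{equation}
\end{thm}

To compare this with \eqref{eqFSW}, start the system from a Poisson process labeled so that $x_0(0)\leq0<x_1(0)$, and put
\begin{equation}
X_t(r)=t^{-1/3}\big(x_{\lfloor t+2rt^{2/3}\rfloor}(t)-2t-2rt^{2/3}\big),\qquad \Astat^{t}(r)=t^{-1/3}\fh(t,rt^{2/3}).
\end{equation}

\begin{cor}\label{corAiry}
Each $\Astat^t$ is an Airy$_{\rm stat}$ process, and there is a single coupling such that for all $t>0$, $r\in\R$ and $y>0$,
\begin{equation}\label{eqCor}
\Pb\big(|X_t(r)-\Astat^{t}(r)|>y\,t^{-1/3}\big)\leq Cy^{-c}.
\end{equation}
\end{cor}
\begin{proof}
The Poisson initial condition arises from ours by moving the particles $n\leq0$ to the left by one independent exponential variable. By \eqref{eqDyn}, no $x_n(t)$ moves by more than this amount. The integer part changes the centering by at most one, and it changes $\fh$ by a Gaussian variable of variance at most one. So \eqref{eqCor} follows from Theorem~\ref{thmMain}. By scale invariance the law of $\Astat^t$ does not depend on $t$, and \eqref{eqFSW} identifies it.
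\end{proof}

The order of the error cannot be lowered. Indeed, $x_{n+1}(t)-x_n(t)-1$ is a centered exponential variable and the corresponding increment of $\fh$ is Gaussian, so the errors at two neighboring labels cannot both be small. A heavy tail is also unavoidable.

\begin{prop}\label{propHeavy}
For every coupling of $x$ and $\fh$, and every $t$,
\begin{equation}
\sup_{n\in\Z}\E\big|x_n(t)-n-t-\fh\big(t,\tfrac{n-t}{2}\big)\big|=\infty.
\end{equation}
In particular, \eqref{eqTail} cannot hold with $c>1$.
\end{prop}

\begin{remark}
Our exponent $c$ is very small. We expect the best exponent to be $1$, but we do not prove this. We also make no claim about the best possible size of the largest error in a big space-time region, or about non-stationary initial data.
\end{remark}

The proof compares the particle system with rescaled copies of itself. For $N\geq1$ and $(s,u)\in\R^2$ write $[s,u]_N=(Ns,\lfloor Ns+2N^{2/3}u\rfloor)$, and let $\hat L(s,k;t,n)=L(s,k;t,n)-(t-s)-(n-k)$. We call
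\begin{equation}\label{eqModel}
\begin{aligned}
h_N(s,u)&=N^{-1/3}\big(x_n(t)-n-t\big),\qquad (t,n)=[s,u]_N,\\
\cL_N(s,u;s',v)&=N^{-1/3}\hat L\big([s,u]_N;[s',v]_N\big)
\end{aligned}
\end{equation}
the heights and passage times of \emph{model $N$}. Model $1$ is the original system, and the KPZ fixed point is reached as $N\to\infty$. The polynomial rate which we need is the following.

\begin{prop}\label{propSheet}
There is $c_0>0$ such that, for all large $N$, one can couple $\cL_N$ and $\cS$ with
\begin{equation}
\Pb\Big(\sup_{|u|,|v|\leq N^{c_0}}|\cL_N(0,u;1,v)-\cS(u,v)|>N^{-c_0}\Big)\leq N^{-c_0}.
\end{equation}\end{prop}

We claim no novelty for a rate of this kind, compare \cite{DV24}. A proof is included because we need it at a fixed time and on growing windows.

\section{Stationary last passage percolation}\label{SectLPP}
\subsection{Conventions}
By \eqref{eqDyn},
\begin{equation}\label{eqVar}
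h_N(s',v)=\max_u\{h_N(s,u)+\cL_N(s,u;s',v)\},
\end{equation}
and the passage times compose in the same way. Exchanging paths at a crossing shows that a \emph{sheet} $S=\cL_N(s,\cdot\,;s',\cdot)$ satisfies
\begin{equation}\label{eqQuad}
S(u,v)+S(u',v')\geq S(u,v')+S(u',v),\qquad u\leq u',\ v\leq v'.
\end{equation}
At fixed times, maximizing labels and optimal paths are almost surely unique, and they are ordered as their endpoints. Since
\begin{equation}\label{eqScale}
T^{-1/3}h_N(Ts,T^{2/3}u)=h_{NT}(s,u),
\end{equation}
model $N$ at time scale $T$ is model $NT$ at time scale one. Every translation of $\R^2$ differs from a symmetry of model $N$ by a spatial shift of size at most $N^{-2/3}$. Such a shift affects none of our estimates, so we state them around the origin only.

The normalization $x_0(0)=0$ singles out one point. To remove it, we add to all heights one independent constant, uniform on $[0,\Lambda)$. We then identify collections of heights which differ by a common multiple of $\Lambda$. Here $\Lambda$ is a power of $2$ exceeding all other scales, and no estimate depends on it. The \emph{profile} $h_N(s,\cdot)$ is now a Markov process in $s$. At each time it is a rescaled random walk with centered exponential steps and an independent uniform value at $0$. We call this law a \emph{stationary profile}.

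Total variation distance is denoted by $\|\cdot\|$. If $\Pb$ and $\Pb'$ are two laws of a pair $(X,Y)$, the triangle inequality gives
\begin{equation}\label{eqCond}
\E\,\big\|\Pb(X\in\cdot\,|\,Y)-\Pb'(X\in\cdot\,|\,Y)\big\|\leq2\|\Pb-\Pb'\|.
\end{equation}
We call $X$ and $Y$ \emph{$\eta$-independent given $Q$} if the law of $(X,Y,Q)$ is within $\eta$ of a law under which $X$ and $Y$ are conditionally independent given $Q$. In this case two applications of \eqref{eqCond} yield
\begin{equation}\label{eqIndep}
\E\,\big\|\Pb(X\in\cdot\,|\,Q,Y)-\Pb(X\in\cdot\,|\,Q)\big\|\leq4\eta.
\end{equation}

\subsection{Time reversal}
The next lemma is a form of Burke's property. For the lattice analogue see \cite{BCS06}.

\begin{lem}\label{lemRev}
Modulo a common shift, $(x_n(0),x_n(t))_{n\in\Z}$ has the same law as $(-x_{-n}(t),-x_{-n}(0))_{n\in\Z}$. Consequently, given $M=h_N(1,\cdot)$, the profile at time $0$ is distributed as
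\begin{equation}\label{eqBack}
v\mapsto-\max_u\{-M(u)+S^-(u,v)\},
\end{equation}
where $S^-(u,v)$ is an independent copy of $\cL_N(0,v;1,u)$.
\end{lem}
\begin{proof}
Consider $m$ consecutive particles, relabeled $1,\dots,m$. By Burke's property \cite[Section~3.2]{FSW15}, the first one is a Brownian motion with drift one. By \cite[Proposition~4.1]{FSW15}, which extends \cite{War07}, the transition density from $\zeta$ to $\xi$ is therefore
\[
e^{\xi_1-\zeta_1-t/2}\det\big[p_t^{(j-i)}(\xi_j-\zeta_i)\big]_{i,j=1}^m .
\]
Here $p_t^{(k)}$ is the $k$-th derivative of the heat kernel, and an iterated integral for $k<0$. Give $\zeta_1$ Lebesgue measure and the gaps their density $e^{\zeta_1-\zeta_m}$. The joint density of $(\zeta,\xi)$ is then $e^{\xi_1-\zeta_m-t/2}$ times the determinant. Both factors are invariant under $(\zeta_i,\xi_i)\mapsto(-\xi_{m+1-i},-\zeta_{m+1-i})$. This proves the first claim. The second follows from \eqref{eqDyn}, since reversing the noise shows that $L(0,-n;t,-k)$ has the law of $L(0,k;t,n)$, jointly in $k$ and $n$.
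\end{proof}

\subsection{A priori bounds}
The variable $\lambda_j=L(0,1;1,j)$ is distributed as the largest eigenvalue of a $j\times j$ GUE matrix \cite{Bar01}. By \cite{LR10}, and by Gaussian concentration for $y>1$,
\begin{equation}\label{eqLR}
\begin{aligned}
\Pb\big(\lambda_j\geq2\sqrt j(1+y)\big)&\leq Ce^{-cjy^{3/2}}, && y>0,\\
\Pb\big(\lambda_j\leq2\sqrt j(1-y)\big)&\leq Ce^{-cj^2y^3}, && 0<y\leq1.
\end{aligned}
\end{equation}

\begin{lem}\label{lemShape}
For every $q$, the following holds with probability $1-\Or(N^{-q})$. For all $0\leq s\leq t\leq N$, $|n|\leq2N$ and $k\leq n$, with $j=n-k+1$,
\begin{equation}
\hat L(s,k;t,n)\leq j^{1/3}\log^2(N+j)-\tfrac13\big(\sqrt{t-s}-\sqrt j\big)^2.
\end{equation}
\end{lem}
\begin{proof}
Put $l=\log^{0.9}(N+j)$ and $d=\sqrt{t-s}-\sqrt j$. For integer $s$ and $t$, a union bound based on \eqref{eqLR} gives
\[
\hat L\leq1-d^2+\sqrt{t-s}\,j^{-1/6}l\leq1-d^2/2+j^{1/3}l+l^2/2 .
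\]
For real $s$ and $t$, prolong the path along its first and last line to integer times. By another union bound this costs at most $2\log(N+j)$.
\end{proof}

From now on $D$ is a large parameter and $N\geq D^{C}$. The exponent $C$ will be increased finitely many times. We say that an event holds \emph{with high probability} if, for each $q$, it fails with probability at most $D^{-q}$ once $D$ and this exponent are large enough. We set $\kappa=1/100$.

\begin{lem}\label{lemTyp}
Let $Z=h_N(0,\cdot)$ and $S=\cL_N(0,\cdot\,;1,\cdot)$, and let $\ell$ be a fixed negative power of $D$. With high probability, for all $u,v\in[-D,D]$:
\begin{enumerate}
\item[(a)] $|Z(u)-Z(0)|\leq D^{2/3}$ and $|S(u,v)+(u-v)^2|\leq D^{\kappa}$;
\item[(b)] moving one argument by at most $\ell$ changes $Z$ and $S$ by at most $D^2\sqrt\ell$;
\item[(c)] the maximizer of $Z+S(\cdot,v)$ is within distance $D^\kappa$ of $v$;
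\item[(d)] the optimal path from $(0,u)$ to $(1,v)$ stays within distance $D^\kappa$ of the interval between $u$ and $v$.
\end{enumerate}
\end{lem}
\begin{proof}
We use \cite{KMT75} and Proposition~\ref{propSheet}, whose proof does not rely on the present lemma. With high probability, $Z-Z(0)$ and $S$ are within $N^{-c_0}$ of a Brownian motion $b$ and an independent Airy sheet, for arguments up to $N^{c_0}$. A union bound over unit squares gives (a) and (b) for $b$ and $\cS$, with room to spare. It also gives
\[
|b(u)-b(v)|+|\cS(u,v)+(u-v)^2|\leq D^\kappa+|u-v|,\qquad u\in\R,\ |v|\leq D.
\]
Hence no $u$ with $|u|\leq N^{c_0}$ and $|u-v|>D^\kappa$ does better than $u=v$. For $|u|>N^{c_0}$, Lemma~\ref{lemShape} gives $S(u,v)\leq-2|u|$, and Bernstein's inequality gives $Z(u)-Z(0)\leq|u|$. This proves (c).

By \cite[Corollary~1.5]{GH23}, the optimal path from $(0,0)$ to $(n,n)$ moves farther than $rn^{2/3}$ from the diagonal with probability at most $Ce^{-cr^3}$, for $r\leq n^{1/10}$. Apply this in model $N$ to the paths from $(0,i)$ to $(1,i)$, for integers $|i|\leq D+1$. Then (d) follows from the ordering of optimal paths.
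\end{proof}

Together with \eqref{eqVar} and \eqref{eqScale}, this proof also shows that $h_N-h_N(0,0)$ converges to $\fh$ in finite-dimensional distributions as $N\to\infty$.

\subsection{Rounding a profile}
\begin{lem}\label{lemRound}
Let $Z$ be a stationary profile, and let $\ell$ be a power of $1/2$ with $\ell\geq2N^{-2/3}$. Let $u_0<\dots<u_{m+1}$ be consecutive points of $\ell\Z$. Let $a(Z)$ consist of $Z$ outside $(u_0,u_{m+1})$ and of the values $Z(u_1),\dots,Z(u_m)$ rounded down to multiples of $\ell^2$. Then the law of $Z$ is within $Cm\ell^{3/2}$ of a law which has the following properties conditionally on $a(Z)$.
\begin{enumerate}
\item[(i)] The restrictions of $Z$ to two disjoint unions of closed grid intervals are independent.
\item[(ii)] The law of $Z$ on $[u_1,u_m]$ depends only on the rounded values.
\end{enumerate}
\end{lem}
\begin{proof}
Given $Z(u_0)$, the density $f$ of $(Z(u_1),\dots,Z(u_{m+1}))$ is a product of rescaled Gamma densities of the increments. These are unimodal with maximum at most $C\ell^{-1/2}$, so $\|\partial_if\|_{L^1}\leq C\ell^{-1/2}$. Averaging $f$ over the rounding intervals of its first $m$ variables changes it by at most $Cm\ell^{3/2}$ in $L^1$. After this change, $Z(u_1),\dots,Z(u_m)$ are independent and uniform given $a(Z)$. The bridges between them are conditionally independent, each depending only on its two endpoints. (They may be defined arbitrarily for endpoints outside the original support.) This gives (i) and (ii).
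\end{proof}

\section{Dyson's Brownian motion -- Proof of Proposition~\ref{propSheet}}\label{SectDyson}
We first treat a fixed number $n$ of lines. By \cite[Theorem~1.3]{DOV22}, the field
\begin{equation}
\cS_n(x,y)=n^{-1/3}\big(L(2n^{2/3}x,1;n+2n^{2/3}y,n)-2n-2n^{2/3}(y-x)\big)
\end{equation}
converges in law to $\cS$, uniformly on compact sets. Let $V_1\geq\dots\geq V_n$ be Dyson's Brownian motion, that is, $n$ standard Brownian motions started at zero and conditioned not to collide. Set
\begin{equation}
A_k(y)=n^{-1/3}\big(V_k(n+2n^{2/3}y)-2n-2n^{2/3}y\big),\qquad R=n^{1/5000}.
\end{equation}
We need three lemmas, which are proved at the end of the section.

\begin{lem}\label{lemFormula}
Jointly in $x,y\in[0,R]$, the field $\cS_n(x,y)$ has the law of
\begin{equation}\label{eqFormula}
\begin{aligned}
\max_{1\leq k\leq n}\Big\{A_k(0)&-\min_{-x=t_0\leq\dots\leq t_k=0}\sum_{i=1}^k\big(A_i(t_i)-A_i(t_{i-1})\big)\\
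&+\max_{0=t_k\leq\dots\leq t_0=y}\sum_{i=1}^k\big(A_i(t_{i-1})-A_i(t_i)\big)\Big\}.
\end{aligned}
\end{equation}
\end{lem}

\begin{lem}\label{lemRigid}
For every $q$, the following holds with probability $1-\Or(n^{-q})$. For $k,|y|\leq n^{1/100}$,
\begin{equation}\label{eqRigid}
\big|A_k(y)+y^2+(3\pi k/2)^{2/3}\big|\leq Rk^{-1/3}.
\end{equation}
For all $k$ and all $y,y'\in[-R,R]$, one has $A_k(0)\leq R-ck^{2/3}$ and
\begin{equation}\label{eqMod}
|A_k(y)-A_k(y')|\leq R|y-y'|^{1/2}+C(R+n^{-1/3}k^{2/3})|y-y'|+n^{-1}.
\end{equation}
\end{lem}

\begin{lem}\label{lemLines}
Let $A'$ be the analogue of $A$ for $2n$ particles. There is a coupling in which, with probability at least $1-Cn^{-1/5}$,
\begin{equation}
|A_k(y)-A'_k(y)|\leq CR^{-13}\qquad\text{for all }k\leq R^{10},\ |y|\leq R.
\end{equation}
\end{lem}

\begin{proof}[Proof of Proposition~\ref{propSheet}]
\emph{Step 1.} By \eqref{eqMod} and the Cauchy--Schwarz inequality, each sum in \eqref{eqFormula} is at most $R^{3/2}k^{1/2}+CR^2+CRn^{-1/3}k^{2/3}$ in absolute value. For $k>R^{10}$ this is $o(k^{2/3})$, so the $k$-th term is below $-ck^{2/3}/2$. The first term is at least $-CR^2$. Hence only $k\leq R^{10}$ matters, and then \eqref{eqFormula} is Lipschitz with constant $5R^{10}$ in the supremum norm of the lines. The same holds for $2n$ particles.

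By Lemma~\ref{lemLines}, the laws of $\cS_n$ and $\cS_{2n}$ on $C([0,R]^2)$ have Prokhorov distance at most $CR^{-3}$. Summing this bound over $n,2n,4n,\dots$ gives the same estimate for $\cS_n$ and $\cS$. By translation invariance and Strassen's theorem, there is a coupling in which
\begin{equation}\label{eqRows}
|\cS_n-\cS|\leq CR^{-3}\quad\text{on }[-R/2,R/2]^2
\end{equation}
with probability at least $1-CR^{-3}$.

\emph{Step 2.} We pass from fixed lines to fixed times. Put $m_0=\lceil N^{3/4}\rceil$, $m_1=\lfloor N\rfloor-m_0$ and $n=m_1-m_0+1$. For $|u|,|v|\leq R/4$, let $m$ and $m'$ be the labels of $[0,u]_N$ and $[1,v]_N$. Then
\begin{equation}\label{eqThree}
\hat L(0,m;N,m')=\max_{a\leq b}\big\{\hat L(0,m;a,m_0)+\hat L(a,m_0;b,m_1)+\hat L(b,m_1;N,m')\big\}.
\end{equation}
The middle term equals $1+n^{1/3}\cS_n(x,y)$ for a copy of $\cS_n$, where $a=m_0+2n^{2/3}x$ and $b=m_0+n+2n^{2/3}y$. We couple this copy as in \eqref{eqRows}.

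At $a_0=m_0-m$ and $b_0=N-m'+m_1$, the two outer terms are at least $-N^{1/4}\log^2N$, by \eqref{eqLR} and a union bound over $m$ and $m'$. The middle term is at least $-CR^2N^{1/3}$ there. Lemma~\ref{lemShape} then forces the maximizer in \eqref{eqThree} to satisfy
\[
|a-a_0|+|b-b_0|\leq CRN^{1/6+3/8}\leq N^{3/5}.
\]
It also bounds the outer terms from above by $CN^{1/4}\log^2N$. For such $a$ and $b$ we have $(x,y)=(-u,-v)+\Or(N^{-1/15})$. Moreover $n/N=1+\Or(N^{-1/4})$. By \eqref{eqRows} and the modulus of continuity of $\cS$, we get $|\cL_N(0,u;1,v)-\cS(-u,-v)|\leq CR^{-3}$ for all these $u,v$, with probability at least $1-CR^{-3}$. The proposition follows with $c_0=10^{-4}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemFormula}]
We use the continuous RSK correspondence as set up in \cite[Sections~4 and~5]{DOV22}. Define $W$ by letting $W_1(t)+\dots+W_k(t)$ be the largest weight of $k$ disjoint paths crossing the $n$ lines during $[0,t]$. Define $W^*$ in the same way from the noise on $[0,n]$, with both time and the order of the lines reversed. Each of $W$ and $W^*$ is a Dyson Brownian motion \cite{OY02}, and $W^*(n)=W(n)$.

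By \cite[Proposition~4.1]{DOV22}, last passage values across all $n$ lines, for one or several disjoint paths, do not change when the lines are replaced by $W_n,\dots,W_1$. In particular $W^*$ is a function of $W|_{[0,n]}$. Writing $W[\,\cdot\to\cdot\,]$ for last passage values in $W$, we also get for $0\leq a\leq n\leq b$ that
\[
L(a,1;b,n)=\max_k\big\{W[(a,n)\to(n,k)]+W[(n,k)\to(b,1)]\big\}.
\]
The reversal lemma \cite[Lemma~5.3]{DOV22} states that
\[
W[(a,n)\to(n,k)]=W_k(n)-\min_{n-a=t_0\leq\dots\leq t_k=n}\sum_{i=1}^k\big(W^*_i(t_i)-W^*_i(t_{i-1})\big).
\]
Let $V$ be equal to $W^*$ up to time $n$ and to $W$ afterwards. By the Markov property of $W$, this is again a Dyson Brownian motion. Rescaling gives \eqref{eqFormula}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemRigid}]
The vector $V(t)/\sqrt t$ consists of GUE eigenvalues. By rigidity \cite{EYY12}, for any $\varepsilon>0$ the $k$-th of them is within $n^{\varepsilon-1/6}\min(k,n+1-k)^{-1/3}$ of its semicircle quantile, with probability $1-\Or(n^{-q})$. This gives the bound on $A_k(0)$, as well as $|\E A_k(0)|\leq R+Ck^{2/3}$. After Taylor expansion it gives \eqref{eqRigid} for each fixed $y$, with room to spare.

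The law of $V$ is a limit of Gaussian measures conditioned on convex sets. Such conditioning preserves Gaussian concentration, so $A_k(y)-A_k(y')$ is sub-Gaussian around its mean with variance parameter $2|y-y'|$; compare \cite{Wu}. Since $\E V_k(t)$ is proportional to $\sqrt t$, the derivative of $\E A_k(y)$ is $\Or(|y|+n^{-1/3}|\E A_k(0)|)$. Chaining now gives \eqref{eqMod}. The same estimate extends \eqref{eqRigid} from a grid of mesh $n^{-2}$ to all $|y|\leq n^{1/100}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemLines}]
\emph{Step 1.} We first match the two systems at one time. The GUE kernel in edge scaling is \cite{TW96}
\[
K_n(x,y)=\frac12\int_0^\infty\D z\,\big(\phi(x+z)\psi(y+z)+\psi(x+z)\phi(y+z)\big),
\]
where $\phi$ and $\psi$ are the rescaled Hermite functions of degrees $n$ and $n-1$. By their uniform Airy asymptotics \cite[Chapter~11]{Olv74}, both differ from $\Ai(x)$ by at most $Cn^{-1/4}e^{-\max(x,0)}$ for $x\geq-n^{1/100}$. Restrict $K=K_n$ and $K'=K_{2n}$ to $(-R^{29},\infty)$. Estimating the two factors in Hilbert--Schmidt norm, we find that the traces are at most $CR^{58}$. Likewise the trace norm $\beta$ of $K-K'$ is at most $Cn^{-1/4}R^{58}$.

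If $0\leq K_1\leq K_2\leq1$, the determinantal process with kernel $K_1$ can be realized as a subset of the one with kernel $K_2$, see \cite{Gol10,Lyo14}. Their distance in total variation is then at most $\Tr(K_2-K_1)$. The operator $(1-\beta)(K+(K'-K)_+)$ is at most $1$, and it dominates both $(1-\beta)K$ and $(1-\beta)K'$. Hence the processes with kernels $K$ and $K'$ have distance at most $\beta(2+\Tr K+\Tr K')\leq Cn^{-1/5}$.

Let $m=\lfloor R^{42}\rfloor$. By rigidity, the top $m$ points lie in $(-R^{29},\infty)$. We apply a maximal coupling at $y=-R$. Passing from the edge scaling to $A_k(-R)+R^2$ changes these points by $\Or(n^{-1/4})$. So, with probability at least $1-Cn^{-1/5}$, we have $|A_k(-R)-A_k'(-R)|\leq R^{-13}$ for $k\leq m$.

\emph{Step 2.} Next sample, in each system, line $m+1$ on $[-R,R^{15}]$ and the top $m$ values at $y=R^{15}$. By \eqref{eqRigid}, the former differ by at most $CR^{-13}$ and the latter by at most $CR$. Thus all boundary data differ by at most the affine function
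\[
\varphi(y)=CR^{-13}+CR^{-14}(y+R).
\]
Given these data, the top $m$ lines are Brownian bridges conditioned to stay ordered and above line $m+1$.

We use a monotone coupling, as in \cite{CH14,AH23}. Discretize time, and run the heat-bath dynamics for both systems with common uniform variables. An update takes a quantile of a Gaussian law, centered at the mean of the two neighbors in time and truncated by the adjacent lines. It is increasing in these four values, and it commutes with adding an affine function to all lines. So it preserves $|A_k-A_k'|\leq\varphi$. This bound can be arranged initially, by placing the lines at fixed distances above line $m+1$. Passing to equilibrium and refining the discretization gives a coupling with $|A_k-A_k'|\leq\varphi$ for $k\leq m$. On $[-R,R]$ we have $\varphi\leq CR^{-13}$.
\end{proof}

\section{Continuity of the transition probability}\label{SectFeller}
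From here on $D$ is a power of $8$. We show that a small local change of the profile hardly affects the law of the entire profile at a later time. Let $P(Z,\cdot)$ be the law of $h_N(2,\cdot)$ given $h_N(0,\cdot)=Z$.

\begin{prop}\label{propFeller}
Let $Z$ and $Z'$ be two stationary profiles, coupled in any way. Let $\mathcal E$ be the event that $\sup|Z-Z'|\leq D^{-125}$ and that $Z=Z'$ outside $[-D,D]$. Then
\begin{equation}
\E\big[\mathbf 1_{\mathcal E}\,\|P(Z,\cdot)-P(Z',\cdot)\|\big]\leq C/D.
\end{equation}
The same holds for the transition probability backward in time.
\end{prop}

Let $M$ be the profile at the intermediate time $1$. In this section $\ell=D^{-40}$, and $a=a(M)$ is as in Lemma~\ref{lemRound} with $u_0=-2D$ and $u_{m+1}=2D$.

\begin{lem}\label{lemMid}
The profiles at times $0$ and $2$ are $C/D$-independent given $a$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{propFeller}]
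Let $\mu_a$ be the law of the profile at time $2$ given $a$. By Lemma~\ref{lemMid} and \eqref{eqIndep},
\[
\E\,\big\|P(Z,\cdot)-\E[\mu_{a(M)}\,|\,Z]\big\|\leq C/D.
\]
The same holds for $Z'$. Evolve $Z$ and $Z'$ with the same independent noise to $M$ and $M'$. It suffices to show that $\Pb(\mathcal E,\,a(M)\neq a(M'))\leq C/D$.

By Lemma~\ref{lemTyp}(c) and ordering, with high probability all $|v|\geq2D$ have their maximizers outside $[-D,D]$, for both profiles. On $\mathcal E$ we then have $M(v)=M'(v)$ for these $v$. Also $\sup|M-M'|\leq D^{-125}$. Each of the at most $4D^{41}$ grid values of $M$ is uniform modulo $\ell^2=D^{-80}$. So the probability that $\mathcal E$ occurs and some value is rounded differently is at most $8D^{41+80-125}$. The backward statement follows from Lemma~\ref{lemRev}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemMid}]
By Lemma~\ref{lemRev} and the Markov property, the profiles $Z^-$ at time $0$ and $Z^+$ at time $2$ can be written as
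\begin{equation}\label{eqPM}
Z^\pm(v)=\pm\max_u\{\pm M(u)+S^\pm(u,v)\},
\end{equation}
with $M$, $S^+$ and $S^-$ independent. Both sheets satisfy \eqref{eqQuad}. Lemma~\ref{lemTyp} applies to $(M,S^+)$ and, after a reflection of space, to $(-M,S^-)$. We use it with parameter $4D$ and put $\beta=16D^2\sqrt\ell=16D^{-18}$.

\emph{Step 1.} We locate the maximizers using only $a$ and the sheets. Let $\hat M$ be equal to $M$ outside $(-2D,2D)$, and to the rounded value at the nearest interior grid point otherwise. Then $\hat M$ is a function of $a$, and $|M-\hat M|\leq2\beta$ with high probability. Put
\[
f^\pm=\pm M+S^\pm(\cdot,-3D),\qquad \hat f^\pm=\pm\hat M+S^\pm(\cdot,-3D).
\]
Let $J^\pm$ be the union of those grid intervals $[u_i,u_{i+1}]$ for which $\hat f^\pm\leq\hat f^\pm(u_i)+6\beta$ on $[u_i,u_i+1]$. This set is a function of $(a,S^\pm)$.

We claim that with high probability every maximizer $u^*\in(-2D,2D)$ in \eqref{eqPM}, for any $v\in\R$, lies in $J^\pm$. By Lemma~\ref{lemTyp}(c) and ordering, it belongs to some $v\geq-3D$. Then \eqref{eqQuad} shows that $f^\pm\leq f^\pm(u^*)$ to the right of $u^*$. If $u^*\in[u_i,u_{i+1}]$, Lemma~\ref{lemTyp}(b) gives $f^\pm\leq f^\pm(u_i)+2\beta$ on $[u_i,u_i+1]$. The claim follows.

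\emph{Step 2.} We show that $\Pb(J^+\cap J^-\neq\emptyset)\leq C/D$. If the two sets meet, they share a grid point $u$. Outside an event of negligible probability, both $f^+$ and $f^-$ then exceed their values at $u$ by at most $12\beta$ on $[u,u+D^{-2}]$. Write $\Delta$ for increments from $u$. On this interval we have
\begin{equation}\label{eqOrdered}
\Delta S^-(\cdot,-3D)-12\beta\leq\Delta M\leq-\Delta S^+(\cdot,-3D)+12\beta.
\end{equation}
By Proposition~\ref{propSheet} and \cite{KMT75}, we may replace $M$ by a Brownian motion and $S^\pm$ by independent Airy sheets, if we replace $12$ by $13$.

On a unit interval, the increments of the Airy$_2$ process have a density with respect to Brownian motion of variance $2$, and this density lies in every $L^p$, $p<\infty$ \cite{CHH23}. The parabolas add drifts of size $\Or(D)$ over a length $D^{-2}$, so their Girsanov factors are bounded in every $L^p$ as well. For three independent Brownian motions of equal variance, \eqref{eqOrdered} is a non-collision event with initial gaps $\Or(\beta)$. By the Karlin--McGregor formula its probability is at most $C(\beta D)^3$. By H\"older's inequality, \eqref{eqOrdered} therefore has probability at most $C(\beta D)^{5/2}\leq CD^{-42.5}$. There are $4D^{41}+1$ grid points, which proves the bound.

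\emph{Step 3.} Restrict the maxima in \eqref{eqPM} to $J^\pm\cup\{|u|\geq2D\}$, and give $M$ the modified law of Lemma~\ref{lemRound}. This changes the law of $(Z^-,Z^+,a)$ by at most $C/D$. Let $M''$ be a conditionally independent copy of $M$ given $a$. The event $J^+\cap J^-=\emptyset$ is determined by $(a,S^+,S^-)$. On this event, by Lemma~\ref{lemRound}(i), using $M''$ in place of $M$ in the formula for $Z^+$ does not change the joint law. After this replacement, $Z^+$ and $Z^-$ are conditionally independent given $a$.
\end{proof}

\begin{remark}
Step~2 is a quantitative relative of the fact that geodesics and their dual interfaces in the directed landscape avoid each other, see \cite{Bha23}.
\end{remark}

\section{Boxes and their signatures}\label{SectBoxes}
\begin{defin}\label{DefBox}
The \emph{box} of scale one and parameter $D$ is $B=[0,1]\times[-D,D]$. Its \emph{core} is $[1/D,1-1/D]\times[-D+\sqrt D,D-\sqrt D]$. Put $\tau=D^{-8000}$ and $\ell=\tau^8$.
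\begin{itemize}
\item The \emph{content} $I_B$ consists of $h_N(0,\cdot)$ on $[-D,D]$ and of the noise in $B$. We write $\cL_N^B$ for passage times over paths which use only this noise.
\item The \emph{signature} $Q_B$ is the list of the numbers
\begin{equation}\label{eqSign}
\begin{aligned}
&h_N(0,u), && |u|\leq D,\\
&\cL^B_N(i\tau,u;(i+1)\tau,v), && 0\leq i<1/\tau,\quad |u|,|v|\leq D-\sqrt\tau,
\end{aligned}
\end{equation}
with $u,v\in\ell\Z$, each rounded down to a multiple of $\ell^2$. The rounded value of $h_N(0,0)$ is the \emph{mark} of $B$.
\item The \emph{exterior} $O_B$ consists of all heights and all noise at times $s\leq-2/D$ and $s\geq1+2/D$. It also contains the profile at time $0$ and the noise during $[0,1]$, both restricted to $|u|\geq D+1$.
\end{itemize}
A box of scale $T$ is a translate of $[0,T]\times[-DT^{2/3},DT^{2/3}]$. All these notions are carried over to it by \eqref{eqScale}.
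\end{defin}

\subsection{Screening}
\begin{prop}\label{propScreen}
The content $I_B$ and the exterior $O_B$ are $C/D$-independent given $Q_B$.
\end{prop}

The signature determines the passage times well inside the box to high precision, but it says nothing about the noise next to the lateral sides. The following lemma shows that this noise has little effect. Its role is similar to that of resampling a thin strip in percolation \cite{SS11}; for strips in time in the directed landscape see \cite{HP24}.

\begin{lem}\label{lemResample}
Resample the noise in $B$ conditionally on $Q_B$, keeping the profile at time $0$ and all other noise. With probability at least $1-C/D$, this changes $h_N(1,\cdot)$ by at most $D^{-252}$ on $[-2D,2D]$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{propScreen}]
Let $\xi=(Z,\omega)$ consist of the profile at time $0$ and the noise during $[0,1]$. These two are independent. Let $\omega'$ arise from $\omega$ as in Lemma~\ref{lemResample}. Let $Z'$ be a conditionally independent copy of $Z$ given $a(Z)$, where $a$ is as in Lemma~\ref{lemRound} with $u_1=-D$ and $u_m=D$. Then $\xi'=(Z',\omega')$ has the law of $\xi$. It has the same signature, and the same data in $|u|\geq D+1$. Let $I_B'$ be its content.

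By Lemma~\ref{lemRound}(ii) and \eqref{eqCond}, the conditional law of $I_B'$, given the whole original system, is within $C/D$ in mean of a law depending only on $Q_B$. Thus $I_B'$ and $O_B$ are $C/D$-independent given $Q_B$. It remains to show that $(I_B',O_B)$ is within $C/D$ of $(I_B,O_B)$ in law.

Let $Z_1$ and $Z_1'$ be the profiles at time $1$ produced by $\xi$ and $\xi'$. All four profiles $Z,Z',Z_1,Z_1'$ are stationary. By Lemma~\ref{lemTyp}(b), $\sup|Z-Z'|\leq\tau$ with high probability. Together with Lemma~\ref{lemResample} and \eqref{eqVar}, this gives $|Z_1-Z_1'|\leq D^{-251}$ on $[-2D,2D]$ with probability at least $1-C/D$. For $|v|\geq2D$, the optimal paths to $(1,v)$ avoid $[0,1]\times[-D-1,D+1]$ in both systems, by Lemma~\ref{lemTyp}(c),(d) and ordering. So $Z_1(v)=Z_1'(v)$ for all these $v$, with high probability.

Now apply Proposition~\ref{propFeller} at time scale $1/D$ and with parameter $D^2$. This rescaling multiplies lengths by $D^{2/3}$ and heights by $D^{1/3}$, so its hypotheses hold. We use it forward in time for $Z_1,Z_1'$ and backward in time for $Z,Z'$. By the Markov property, the conditional laws of the exterior given $\xi$ and given $\xi'$ then differ by at most $C/D$ in mean. Sampling the exterior from the second law produces, together with $I_B'$, a copy of $(I_B,O_B)$.
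\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemResample}]
Condition on the initial profile, on the noise outside $B$ and on $Q_B$. The pieces of noise in $B$ which belong to the time intervals $[i\tau,(i+1)\tau]$ remain independent. Let $F_v$ be $h_N(1,v)-h_N(0,v)$, truncated at $\pm D$. Write $F_v^i$ for its value after resampling piece $i$ only, and $F_v'$ for its value after resampling all pieces. The Efron--Stein inequality gives
\begin{equation}\label{eqES}
\E(F_v-F_v')^2\leq2\sum_i\E\big[(F_v-F_v^i)_+^2\big].
\end{equation}

Let $S_i$ and $S_i'$ be the sheets of the $i$-th time interval before and after resampling. They have the same law. We apply Lemma~\ref{lemTyp} to both, at time scale $\tau$ and with parameter $1/\tau$. Note that $\tau^{2/3-\kappa}$ is much smaller than $\sqrt\tau$. With high probability the following holds.
\begin{itemize}
\item By (a), $|S_i-S_i'|\leq2\tau^{1/3-\kappa}$ on $[-3D,3D]^2$.
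\item By (d), the restricted passage times in \eqref{eqSign} equal the unrestricted ones. Their rounded values agree, so by (b) we have $|S_i-S_i'|\leq\ell^2+4\tau^{-2}\sqrt\ell\leq\tau$ on $[-D+\sqrt\tau,D-\sqrt\tau]^2$.
\item By (d), $S_i=S_i'$ when both arguments lie in $[D+\sqrt\tau,3D]$, or both lie in $[-3D,-D-\sqrt\tau]$.
\end{itemize}

Let $\gamma_v(i)$ be the position at time $i\tau$ of the optimal path for $h_N(1,v)$. With high probability, for $|v|\leq2D$ this path stays in $[-3D,3D]$. By (c) at time scale $\tau$, it satisfies $|\gamma_v(i+1)-\gamma_v(i)|\leq\sqrt\tau$. Using the same positions after the resampling, we obtain
\begin{equation}\label{eqInfl}
(F_v-F_v^i)_+\leq\tau+2\tau^{1/3-\kappa}\,\mathbf 1\big\{\big||\gamma_v(i)|-D\big|\leq2\sqrt\tau\big\}.
\end{equation}
The law of the system is invariant under shifts of the labels. Hence each label at time $i\tau$ is used, on average, by exactly one label at time $1$. Therefore the expectation of the indicator in \eqref{eqInfl}, integrated over $v$, is at most $C\sqrt\tau$. The exceptional events are negligible because $|F_v|\leq D$. From \eqref{eqES} we get
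\begin{equation}\label{eqL2}
\int_{-2D}^{2D}\D v\,\E(F_v-F_v')^2\leq C\tau^{-1}\big(D\tau^2+\tau^{2/3-2\kappa}\sqrt\tau\big)\leq\tau^{1/7}.
\end{equation}

With high probability the truncation is inactive on $[-2D,2D]$, by Lemma~\ref{lemTyp}(a),(c). Suppose that the two profiles at time $1$ differ by more than $\theta=D^{-252}$ somewhere in this interval. Both are stationary, so by Lemma~\ref{lemTyp}(b) they differ by at least $\theta/2$ on a subinterval of length $\theta^2D^{-5}$. By \eqref{eqL2} and Markov's inequality, this has probability at most $4\tau^{1/7}D^{1013}\leq1/D$.
\end{proof}

\subsection{Comparison of two models}
Let $D'$ be a power of $8$ with $\sqrt D\leq D'\leq D$. Consider a family of disjoint boxes of scale $(D')^{-3}$ and parameter $D'$, which lie in the core of $B$ and start at multiples of $D^{-4}$. We call them the \emph{children} of $B$. Let $Y_B$ be the list of their signatures, computed with
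\begin{equation}\label{eqInner}
\max_{|u|\leq D}\{h_N(0,u)+\cL_N^B(0,u;s,v)\}
\end{equation}
in place of $h_N(s,v)$. Then $Y_B$ is a function of the content $I_B$.

\begin{prop}\label{propCompare}
With probability at least $1-1/D$, the list $Y_B$ consists of the true signatures of the children. For any two models $N,N'\geq D^C$, the laws of $(Q_B,Y_B)$ are within $1/D$ of each other.
\end{prop}
\begin{proof}
The number of entries in $(Q_B,Y_B)$ is bounded by a fixed power of $D$, and so are the inverse rounding steps. Apply Lemma~\ref{lemTyp}(c),(d) at time scale $s\in[1/D,1]$ with parameter $D^2$. It shows that \eqref{eqInner} equals $h_N(s,v)$ with high probability, for any given point $(s,v)$ of the core. This proves the first claim. As in the previous proof, all restricted passage times in the signatures equal the unrestricted ones with high probability.

All times involved are multiples of $\sigma=D^{-8003}$. Fix a large $q$. By Proposition~\ref{propSheet}, we can couple the sheets of the two models, independently in each interval $[i\sigma,(i+1)\sigma]$, so that with high probability they differ by at most $\sigma D^{-q}$ on $[-2D,2D]^2$. By \cite{KMT75}, we can couple the initial profiles within $D^{-q}$ on $[-2D,2D]$. All relevant optimal paths stay in $[-2D,2D]$ in both models, with high probability. So, before rounding, corresponding entries differ by at most $2D^{-q}$.

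A height is uniform modulo its rounding step. By Proposition~\ref{propSheet}, a passage time is with high probability within $D^{-q}$ of a shifted and scaled Tracy--Widom variable. This variable has a density of bounded variation, and its scale exceeds the rounding step. In both cases, an entry with rounding step $\varrho$ is rounded differently in the two models with probability at most $CD^{-q}/\varrho$. For large $q$ the sum over all entries is less than $1/(2D)$.
\end{proof}

\section{Multi-scale coupling -- Proof of Theorem~\ref{thmMain}}\label{SectCoupling}
Fix $\alpha\in(0,1/10)$ so small that the results of Section~\ref{SectBoxes}, and the use of Lemma~\ref{lemTyp} below, are valid for $N\geq D^{1/\alpha}$. Let $T_0$ be a large power of $8$. Recursively, let $D_k$ be the largest power of $8$ not exceeding $T_k^\alpha$, and put $T_{k+1}=T_kD_k^3$. For large $T_0$ we have $8D_k\leq D_{k+1}\leq D_k^2$ and $T_{k+1}\leq T_k^2$.

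The boxes of \emph{level} $k$ have scale $T_k$ and parameter $D_k$. The midpoints of their bottom sides form the lattice
\begin{equation}
(1+2/D_k)T_k\Z\times(2D_k+1)T_k^{2/3}\Z.
\end{equation}
Fix a top level $K$. We \emph{retain} the box of level $K$ at the origin. Going down, we retain a box of level $k-1$ if it lies in the core of a retained box of level $k$. These are children in the sense of Proposition~\ref{propCompare}. We record two geometric facts.
\begin{enumerate}
\item[(G1)] Let $B$ be a retained box of level $k$. The contents of the other boxes of level $k$, and the marks of all retained boxes of higher levels, are functions of $O_B$.
\item[(G2)] The cores of the retained boxes of level $k$ cover the top box up to a fraction $CD_k^{-1/2}$.
\end{enumerate}
The first part of (G1) is due to the spacing of the lattice. For the second part, note that $B$ lies in the core of a box of each level $j$ with $k<j\leq K$. So its distance in time from the bottom sides of level $j$ is at least $T_j/D_j\geq T_k$. For (G2), the fraction lost at level $j$ is at most $CD_j^{-1/2}$.

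By \eqref{eqScale}, every model $N\geq1$ is seen in a box of level $k$ as model $NT_k\geq D_k^{1/\alpha}$. Hence Section~\ref{SectBoxes} applies at all levels, uniformly in $N$.

\begin{prop}\label{propMarks}
For all $K$ and $N\geq1$ there is a coupling of models $1$ and $N$ with the following property. For every $k\leq K$ and every retained box of level $k$, its marks in the two models differ with probability at most $C/D_k$. The constant $C$ does not depend on $K$, $N$ or $\Lambda$.
\end{prop}
\begin{proof}
Put $p_k=C_*\sum_{j=k}^KD_j^{-1}$ with a large constant $C_*$. We show by downward induction on $k$ that there is a coupling with two properties. The signatures of each retained box of level $k$ differ with probability at most $p_k$. The marks of each retained box of level $j>k$ differ with probability at most $p_j$. For $k=K$ this follows from Proposition~\ref{propCompare}, and the case $k=0$ gives the proposition.

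Assume the claim for some $k\geq1$. Sample these signatures and marks for both models from the given coupling, and discard everything else. Go through the retained boxes $B$ of level $k$ one at a time. In each model, consider the conditional law of $Y_B$ given the data of that model sampled so far. Draw the two lists $Y_B^1$ and $Y_B^N$ from a maximal coupling of these two laws. At the end, sample the rest of each model from its conditional law. Each model then has the correct distribution, and the joint law of the marks of levels $j\geq k$ is unchanged.

Let $\nu^1_Q$ and $\nu^N_Q$ be the laws of $Y_B$ given $Q_B=Q$ in the two models. By (G1), the data sampled before $Y_B$ form a function of $(Q_B,O_B)$, and they include $Q_B$. By Proposition~\ref{propScreen} and \eqref{eqIndep}, the conditional law used in each model is therefore within $C/D_k$ in mean of the corresponding $\nu_{Q_B}$. By Proposition~\ref{propCompare} and \eqref{eqCond}, we have $\E\|\nu^1_{Q^1_B}-\nu^N_{Q^1_B}\|\leq2/D_k$. Hence
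\begin{equation}
\Pb(Y_B^1\neq Y_B^N)\leq\Pb(Q_B^1\neq Q_B^N)+C/D_k\leq p_k+C/D_k.
\end{equation}
In each model, $Y_B$ lists the true signatures of the children except with probability $1/D_k$. This proves the claim for $k-1$ if $C_*$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
\emph{Step 1.} Fix $K$ and use the coupling of Proposition~\ref{propMarks}. Let $z$ be a point in the core of a retained box of level $k$. In the units of that box, apply Lemma~\ref{lemTyp}(a),(c) with parameter $D_k^2$ to the time between the bottom side and $z$. It shows that, in either model, the height at $z$ is within $D_k^2T_k^{1/3}$ of the mark with probability at least $1-1/D_k$. Hence
\begin{equation}\label{eqModL}
\Pb\big(\mathrm{dist}(h_1(z)-h_N(z),\Lambda\Z)>T_k\big)\leq C/D_k.
\end{equation}

Write $h^\circ_N=h_N-h_N(0,0)$, and let $G\in[-\Lambda/2,\Lambda/2)$ represent $h_1(0,0)-h_N(0,0)$. The laws of $h_1^\circ$ and $h_N^\circ$ do not depend on $\Lambda$. So, as $\Lambda\to\infty$, the bound \eqref{eqModL} becomes a bound on $|h_1^\circ(z)-h_N^\circ(z)+G|$. Let first $\Lambda$ and then $N$ tend to infinity along subsequences. Here we regard $G$ as an element of the compact space $[-\infty,\infty]$ and record $h_N^\circ$ at rational points. We obtain a coupling of $x$, $\fh$ and $G$. Set
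\begin{equation}\label{eqDefe}
e(t,n)=x_n(t)-n-t-\fh\big(t,\tfrac{n-t}{2}\big)+G,
\end{equation}
so that $e(0,0)=G$. Then $\Pb(|e(t,n)|>T_k)\leq C/D_k$ whenever $(t,\frac{n-t}2)$ lies inside the core of a retained box of level $k\leq K$. This holds first for rational $t$, and then for all $t$ by continuity.

\emph{Step 2.} Choose an independent point $(t,n)\in\R\times\Z$, uniformly among those with $(t,\frac{n-t}2)$ in the top box. Consider the triple formed by the increments of $x$ around $(t,n)$, the increments of $\fh$ around $(t,\frac{n-t}2)$, and the number $e(t,n)$. Its first two components have the laws of $x$ and $\fh$. By Step~1 and (G2), the third satisfies
\begin{equation}\label{eqAvg}
\Pb(|e(t,n)|>T_k)\leq CD_k^{-1/2},\qquad k\leq K.
\end{equation}

The laws of these triples are tight, with the locally uniform topology on the fields and with $[-\infty,\infty]$ for the last component. Take a limit point as $K\to\infty$. By \eqref{eqAvg} its last component is almost surely finite. Use it as $G$ to define $e$ by \eqref{eqDefe}. Then \eqref{eqMain} holds. The group $\R\times\Z$ acts continuously on triples, and a fixed translation changes only a vanishing fraction of the top box as $K\to\infty$. So the limit is stationary.

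Finally, \eqref{eqAvg} holds in the limit for all $k$. If $T_k\leq y<T_{k+1}$, then $D_k\geq T_k^\alpha/8\geq y^{\alpha/2}/8$. This gives \eqref{eqTail} with $c=\alpha/4$.
\end{proof}

\section{Heavy tail of the error -- Proof of Proposition~\ref{propHeavy}}\label{SectHeavy}
The obstruction is the third cumulant of the gaps.

\begin{proof}[Proof of Proposition~\ref{propHeavy}]
Fix $t$, put $e_n=x_n(t)-n-t-\fh(t,\frac{n-t}2)$, and suppose that $\sup_n\E|e_n|<\infty$. Average the joint law of $(e_n)$ and of the two sequences of increments over shifts of $n$, and take a weak limit. By Fatou's lemma we obtain a stationary coupling with $\E|e_0|<\infty$ and
\[
\Sigma_n=\Gamma_n+e_n-e_0,\qquad n\in\Z.
\]
Here $\Sigma$ and $\Gamma$ are two-sided random walks with centered exponential and standard Gaussian steps, respectively.

Since $\E\,e^{\mathrm i\theta\Sigma_n}=(e^{-\mathrm i\theta}/(1-\mathrm i\theta))^n$, we have
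\begin{equation}\label{eqSkew}
\lim_{n\to\infty}\sqrt n\;\E\big[\sin(\Sigma_n/\sqrt n)-\sin(\Gamma_n/\sqrt n)\big]=-\tfrac13e^{-1/2}.
\end{equation}
On the other hand, the variables $e_n-e_0$ are uniformly integrable. By Taylor's formula and stationarity, the expression under the limit equals
\begin{equation}\label{eqMix}
\E\big[e_0\cos(\Gamma_{-n}/\sqrt n)\big]-\E\big[e_0\cos(\Gamma_n/\sqrt n)\big]+o(1).
\end{equation}
Approximate $\E[e_0\,|\,\Gamma]$ in $L^1$ by a function of finitely many steps of $\Gamma$. This shows that both expectations in \eqref{eqMix} converge to $e^{-1/2}\,\E e_0$. So \eqref{eqMix} tends to zero, in contradiction to \eqref{eqSkew}.
\end{proof}

\end{document}
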